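\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\proof}{\paragraph{Proof~:}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\st}{{\rm st}}
\newcommand{\eps}{\varepsilon}
\newcommand{\area}{\operatorname{area}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\begin{document}
\title{Wermer's theorem on almost complex manifolds
and gluing holomorphic curves to real curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Abstract. We prove that the plurisubharmonic hull of a smooth
real curve in an almost complex Stein manifold of any dimension
is obtained by adding a $J$-complex curve, possibly empty.
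As an application we characterize the smooth Jordan curves
that bound $J$-complex curves.

\section{Introduction}

In this paper we extend Wermer's theorem on the hull of a real
curve to almost complex manifolds. Suppose $(M,J)$ admits
a strictly plurisubharmonic exhaustion function.
We prove (Theorem \ref{hull}) that a smooth Jordan curve
$\gamma\subset M$ either coincides with its plurisubharmonic hull
or bounds a $J$-complex curve, which is then the rest of the hull.
This gives a necessary and sufficient condition for the existence
of a $J$-complex curve with the prescribed boundary $\gamma$
(Corollary \ref{boundary}). The dimension is arbitrary,
and $J$ is only assumed to be smooth.

Our starting point is the work of Sukhov and Tumanov \cite{ST},
which continues \cite{CST}. They glue $J$-holomorphic discs to
real tori in complex dimension 2 by means of coordinates with
$J$-complex fibers. They also point out that in higher dimension
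the method requires $J$-complex hypersurfaces, which a general
structure lacks. Wermer's theorem meets the same obstacle,
because its classical proofs study the fibers of a holomorphic
function on the hull. We replace the fibers by pairs of points
whose difference is steep with respect to a non-holomorphic
projection, and we prove a maximum principle for such pairs.

The paper is arranged as follows.
Section 2 collects facts about $J$-complex curves and about
maximum sets, that is, closed sets on which plurisubharmonic
functions obey the local maximum principle.
Section 3 contains the main step (Theorem \ref{main}): the points
at which a maximum set fails to be a $J$-complex curve again form
a maximum set. On the way we obtain a stability result
(Theorem \ref{stability}) for maximum sets close to an analytic curve.
In Section 4 we describe a maximum set near a suitable point of
a real curve bounding it. Section 5 treats hulls and the boundary
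problem.

In $\C^n$ the theorem is due to Wermer \cite{We} for real analytic
curves. Bishop \cite{Bi} and Stolzenberg \cite{St} developed the
smooth case, and Alexander \cite{Al} the rectifiable one.
Harvey and Lawson \cite{HL} solved the boundary problem for
varieties of all dimensions.
For non-integrable structures, Gromov \cite{Gr} and the authors
of \cite{CST,ST} construct discs whose boundaries are free to move
in a given submanifold. The theory of disc functionals
(see \cite{BK}) deals with discs having most of the boundary near
a given set. Rosay \cite{Ro1} proved the local maximum principle
for hulls. The closest structure results are those of
Taubes \cite{Ta}, Rivi\`ere and Tian \cite{RT}, and
De Lellis, Spadaro and Spolaor \cite{DSS}. They start from a set
or a cycle of finite area with integer multiplicities.
A hull comes with neither, and a priori it could have interior
points. To our knowledge, Theorem \ref{hull} is new already in
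complex dimension 2.

Several ideas are borrowed. The maximum principle for pairs
substitutes for the subharmonicity of the diameters of fibers
\cite{AuW} and for S\l odkowski's results on products of maximum
sets \cite{Sl}. Its proof combines the doubling of variables of
Ishii and Lions \cite{IL} with a logarithmic estimate of the kind
used by Rosay \cite{Ro2}. The non-isotropic scaling in Section 3.4
is the usual one, see \cite{GS}.

\section{Almost complex manifolds and maximum sets}

Throughout, $(M,J)$ is a $C^\infty$ almost complex manifold of
complex dimension $n\ge2$. We write points of $\C^n$ as
$x=(z,w)\in\C\times\C^{n-1}$ and put $\pi(x)=z$.
The part of a set $X$ {\it over} $G\subset\C$ is $X\cap\pi^{-1}(G)$.
Discs and balls are denoted by $D(a,r)$, $D_r=D(0,r)$ and $B(x,r)$.
On a domain of $\C^n$ we write $\|J-J_\st\|$ for the $C^2$ norm.
It does not increase when the domain is magnified.
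Structures converge in $C^2$ on compact sets, and closed sets
converge in the local Hausdorff sense. Every sequence of closed
sets has a convergent subsequence.

Put $d^cu=-du\circ J$. The Levi form of a function $u$ is
$Lu(v)=dd^cu(v,Jv)$. The function is (strictly) plurisubharmonic,
or psh, if $Lu(v)\ge0$ (resp.\ $>0$) for $v\ne0$.
For every $v\in T_xM$ there is a germ of a $J$-holomorphic disc
$f(\zeta)$ with $f(0)=x$ and $\partial_1f(0)=v$, see \cite{NW}.
Here $\partial_1,\partial_2$ are the derivatives in
$\Re\zeta,\Im\zeta$. Differentiating
$\partial_2f=J(f)\partial_1f$ in coordinates, we get
$\Delta f(0)=H_x(v):=(\partial_{Jv}J)v-(\partial_vJ)Jv$. We have
\begin{equation}\label{levi}
Lu(v)=\Delta(u\circ f)(0)=D^2u(v,v)+D^2u(Jv,Jv)+du(H_x(v)).
\end{equation}

A {\it $J$-curve} in $M$ is a closed set $X$, possibly empty, of
locally finite area and without isolated points, which outside a
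closed discrete set is a smooth surface with $J$-invariant tangent
planes. A flat 1-chain supported in a set of zero length vanishes
(\cite{Fe}, 4.1.20), so the current of integration $[X]$ is closed.
It is semicalibrated by the fundamental form of a Hermitian metric.
We use the following known facts.
\begin{itemize}
\item[(A)] The support of a locally integral 2-cycle, almost all of
whose tangent planes are positively oriented $J$-complex lines, is
a $J$-curve. Indeed, a 2-dimensional semicalibrated integral current
has a discrete interior singular set \cite{DSS}; see also \cite{RT}.
\item[(B)] (Monotonicity.) If $X\ni x$ is a $J$-curve in $B(x,R)$
and $r\le R\le1$, then
$$
cr^2\le\area(X\cap B(x,r))\le C_0(r/R)^2\area X .
$$
The constants depend only on $n$ and on a bound for $\|J-J_\st\|$.
We reserve $C_0$ for the case $\|J-J_\st\|\le1$.
\item[(C)] Let $J_j\to J_\st$, and let $X_j$ be $J_j$-curves with
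locally bounded areas. A subsequence of $[X_j]$ converges, together
with the area measures, to a holomorphic chain with positive integer
multiplicities, and the sets $X_j$ converge to its support.
This follows from the compactness theorem for integral currents
\cite{Fe}, King's theorem \cite{Ki} and (B).
\end{itemize}

A closed set $X\subset M$ is a {\it maximum set} if there is no
point $x\in X$ and no $C^2$ function, strictly psh near $x$, whose
restriction to $X$ has a local maximum at $x$.
It suffices to test smooth functions and strict maxima.
Hence if $J_j\to J$, then a limit of $J_j$-maximum sets is a
$J$-maximum set. A non-empty maximum set is not totally
disconnected, because it has no small compact open subsets.

\begin{lemma}\label{test}
{\rm(a)} If a $C^2$ function $u$ has a local maximum on a maximum
set at $x$, then there is $v\ne0$ in $T_xM$ with $du(v)=du(Jv)=0$
and $Lu(v)\le0$.

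{\rm(b)} If a closed set $S$ is not a maximum set, then some smooth
strictly psh function with non-vanishing differential has a strict
local maximum on $S$.
\end{lemma}
\proof
(a) Otherwise $u+K(u-u(x))^2$ is strictly psh near $x$ for large $K$.

(b) Take a strictly psh function $\rho$ with a strict local maximum
on $S$ at $x$. If $d\rho(x)=0$, we may assume that the Hessian is
non-degenerate. The critical points $x(a)$ of
$\rho+\langle a,\cdot\rangle$, for small $a$, fill a neighborhood
of $x$. This neighborhood is not contained in $S$, since $\rho$ has
no local maximum in $M$. Choose $a$ with $x(a)\notin S$, take a
maximum point of the new function on $S$ near $x$, and make the
maximum strict. The lemma is proved.
\medskip

For $J=J_\st$, a maximum set contained in an analytic curve is a
union of its irreducible components. We need two classical theorems.
\begin{itemize}
\item[(D)] Let $Y$ be a $J_\st$-maximum set in $\C^n$ on which $\pi$
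is proper. If $Y$ is an analytic curve over some disc, then $Y$ is
an analytic curve (\cite{Bi,AuW}; see \cite{AW}, Chapter 11).
\item[(E)] Let $Y$ be a $J_\st$-maximum set in a ball. If $Y$ is an
analytic curve outside a compact set, then $Y$ is an analytic curve.
Indeed, the part of $Y$ inside a suitable sphere lies in the
polynomial hull of finitely many smooth closed curves. This hull is
an analytic curve away from them \cite{St}.
\end{itemize}

\section{The singular set of a maximum set}

A point of a closed set $X$ is {\it singular} if $X$ is not a
$J$-curve in any neighborhood of it. Thus branch points of a
$J$-curve do not count as singular. The singular points form a
closed set.

\begin{theorem}\label{main}
The singular set of a maximum set in $(M,J)$ is a maximum set.
\end{theorem}

{\bf Remarks.}

1. Nothing is assumed about the Hausdorff dimension of the set.

2. If $M$ carries a strictly psh function, then a compact maximum set
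is empty. In this case a maximum set that is a $J$-curve outside a
compact set is a $J$-curve everywhere.

3. For $J_\st$ in $\C^2$, the result is close to the theorem of Oka
and Nishino on derived sets of pseudoconcave sets \cite{Ni}.

\subsection{A maximum principle for pairs}

\begin{lemma}\label{product}
Let $X\subset\C^n$ be a maximum set near its points $x$ and $x'$.
Let a $C^2$ function $G$ have a local maximum on $X\times X$ at
$(x,x')$. Then there are $J$-complex lines $\ell$ at $x$ and $\ell'$
at $x'$ with the following property. Let $f,f'$ be germs of discs
centered at $x,x'$, each $J$-holomorphic or $J$-antiholomorphic,
whose differentials at $0$ take values in $\ell,\ell'$.
Then the function $\zeta\mapsto G(f(\zeta),f'(\zeta))$ satisfies
\begin{equation}\label{max}
\nabla G=0,\qquad\Delta G\le0\qquad\mbox{at }\zeta=0.
\end{equation}
\end{lemma}
\proof
We apply the theorem on sums (\cite{CIL}, Theorem 3.2) to the zero
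functions on two locally compact neighborhoods of $x$ and $x'$ in $X$.
For every $\eps>0$ it gives symmetric forms $Q,Q'$ with
$$
Q\oplus Q'\ge D^2G-\eps(D^2G)^2 .
$$
Here $(x,d_xG,Q)$ is a limit of triples $(x_i,p_i,Q_i)$ such that
$x_i\in X$ and
$$
p_i(y-x_i)+\tfrac12Q_i(y-x_i,y-x_i)\le o(|y-x_i|^2),\qquad y\in X,
$$
and the same holds at $x'$. Apply Lemma \ref{test}(a) to the left
side minus $|y-x_i|^2/i$ and let $i\to\infty$. We get a complex line
$\ell$ on which
$$
d_xG(v)=0,\qquad Q(v,v)+Q(Jv,Jv)+d_xG(H_x(v))\le0,
$$
and similarly a line $\ell'$. Adding the two inequalities gives
(\ref{max}) up to an error $O(\eps)(|df|^2+|df'|^2)$.
It remains to take limits of the lines as $\eps\to0$.
The lemma is proved.
\medskip

Put $\Pi=D_3\times\{|w|<1\}$. We call $(X,J)$ {\it $\eta$-flat} if
$X$ is closed in $\Pi$, $|w|\le\eta$ on $X$, and $\|J-J_\st\|\le\eta$
in $\Pi$. The operator $E(x)=(I-J_\st J(x))/2$ satisfies
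$EJ=J_\st E$ and is $O(\eta)$-close to $I$ in $C^2$.
For $x,x'\in X$ put
$$
\xi=(\alpha,\beta)=E(x)(x'-x)\in\C\times\C^{n-1}.
$$
We call the pair $(x,x')$ {\it steep} if
$|\alpha|<|\beta|+|\beta|^{3/2}$. This is an open condition.
Introduce the cone
$$
C(x)=\{(z',w'):|w'-w|\le2|z'-z|\}.
$$
For small $\eta$ we have
\begin{equation}\label{steep}
x'\notin C(x)\ \Longrightarrow\ (x,x')\mbox{ is steep}\
\Longrightarrow\ |z'-z|\le2|w'-w|,\quad 0<|x'-x|\le6\eta .
\end{equation}
Let ${\cal S}$ be the set of steep pairs with $|z|\le2$.

\begin{proposition}\label{pairs}
For every $0<\sigma<1$, the following holds if $\eta$ is small enough.
Let $(X,J)$ be $\eta$-flat, and let ${\cal P}$ be an open and closed
subset of ${\cal S}$. Suppose that for every $(x,x')\in{\cal P}$ we
have $|z|\ge\sigma$ and $X$ is a maximum set near $x$ and $x'$.
Then $|z|>1$ on ${\cal P}$.
\end{proposition}
\proof
The constants $c,C>0$ depend only on $\sigma$ and $n$.
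Choose a smooth non-decreasing function $m>0$ on $[0,\infty)$,
constant near $0$, with $m(t)=t$ for $t\ge1/2$. For $\beta\ne0$ put
$$
N(\xi)=|\beta|+|\beta|^{3/2}-|\beta|\,m(|\alpha|/|\beta|).
$$
This function is smooth, and $N>0$ exactly for steep pairs.
For such pairs $N\le2|\beta|\le C\eta$. Put
$$
G=\chi(N)+\phi(x)+\phi(x'),\qquad
\chi(N)=\sqrt N+\eps\log N,\qquad \phi=|z|^{-2}+|w|^2 .
$$
We have $L\phi(v)\ge c|v|^2$ where $|z|\ge\sigma/2$.

Suppose ${\cal P}$ contains a pair with $|z|\le1$. For small $\eps>0$
we have $G>3/2$ at this pair, while $G<1$ at steep pairs with $|z|=2$.
Also $G\to-\infty$ as $N\to0$. Hence $G$ attains its maximum on
${\cal P}$, and this is a local maximum on $X\times X$.
Take $\ell,\ell'$ from Lemma \ref{product}. For $a\in\ell$ and
$a'\in\ell'$, not both zero, put
$$
p=E(x)a,\qquad p'=E(x')a',\qquad V=|a|+|a'| .
$$
Let $f,f'$ be discs with $\partial_1f(0)=a$ and $\partial_1f'(0)=a'$.
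We regard $\xi$, $N$ and $G$ as functions of $\zeta$ and take all
derivatives at $\zeta=0$. The first relation in (\ref{max}) gives
\begin{equation}\label{first}
\chi'(N)|\nabla N|\le CV .
\end{equation}
We will choose the discs so that $\Delta G>0$.

{\it Case 1: $|\alpha|\le|\beta|/2$.}
Take both discs holomorphic. The vector $q=p'-p$ depends complex
linearly on $(a,a')\in\ell\oplus\ell'$. We can therefore impose one
linear condition on it and arrange that
$$
q=\lambda\xi+(0,q_1),\qquad\lambda\in\C,\qquad q_1\perp\C\beta .
$$
Put $\mu=|q_1|/|\beta|$. We differentiate $\xi=E(f)(f'-f)$ and use
$|a'-a|\le C(|q|+\eta|\xi|V)$. This gives
$$
\partial_1\xi=q+O(\eta|\xi|V),\quad
\partial_2\xi=iq+O(\eta|\xi|V),\quad
\Delta\xi=O(\eta V)(|q|+|\xi|V).
$$
In the present case $|\beta|/2\le N\le2|\beta|$ and
$\partial N/\partial|\beta|\ge1/2$. The derivatives of $\log N$ in
$\xi$ of order $k\le2$ are $O(|\xi|^{-k})$. Furthermore,
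$$
N(\xi+q\zeta)=N(|1+\lambda\zeta|\xi)
+\frac{\partial N}{\partial|\beta|}\,
\frac{|q_1|^2|\zeta|^2}{2|\beta|}+O(|\zeta|^3).
$$
The function $\tau\mapsto\log N(e^\tau\xi)$ is convex with derivative
at least 1, and $\log|1+\lambda\zeta|$ is harmonic.
Hence $t=\log N$ satisfies
$$
|\nabla t|\ge|\lambda|-C\eta V,\qquad
\Delta t\ge\mu^2/2-C\eta V(|\lambda|+\mu+V).
$$
Consequently $\Delta t\ge-C\eta V(|\nabla t|+V)$.
Now $\chi(N)=h(t)$, where $h(t)=e^{t/2}+\eps t$ is convex and
$0<h'\le1$. By (\ref{first}), $h'|\nabla t|\le CV$. Thus
$\Delta G\ge(c-C\eta)V^2>0$.

{\it Case 2: $|\alpha|>|\beta|/2$.}
Here $N=r+r^{3/2}-|\alpha|$, where $r=|\beta|$ and $r/2<|\alpha|<2r$.
Take $f$ holomorphic and $f'$ antiholomorphic. Then
$\Delta\xi=O(\eta V^2)$. Up to $O(\eta rV)$, the differential of $\xi$
is the map $\zeta\mapsto p'\bar\zeta-p\zeta$. In particular
$|\nabla\xi|\ge V/2$.

We choose $a,a'$ so that the first component of this map takes values
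in $\R\alpha$. If one of the lines $E(x)\ell$, $E(x')\ell'$ lies in
$\{z=0\}$, we take the zero vector in the other one. Otherwise we
take the first components of $p'$ and $-p$ equal to $\alpha$.
The Hessian of $|\alpha|$ has kernel $\R\alpha$, so
$\Delta|\alpha|\le C\eta V^2$. The function $|\beta|$ is convex, and
the Hessian of $|\beta|^{3/2}$ is at least $\frac34r^{-1/2}I$.
Therefore
$$
\Delta N\ge\tfrac34r^{-1/2}|\nabla\beta|^2-C\eta V^2 .
$$
By (\ref{first}), $|\nabla N|\le C\sqrt N\,V$. Hence
$$
|\nabla\alpha|\le\bigl|\nabla|\alpha|\bigr|+C\eta V
\le2|\nabla\beta|+C\sqrt\eta\,V,
$$
which implies $|\nabla\beta|\ge cV$. Since $\chi''\ge-\chi'/N$ and
$r\le C\eta$, we obtain
$$
\Delta G\ge\chi'(N)\,(\Delta N-|\nabla N|^2/N)
\ge\chi'(N)\,(cr^{-1/2}-C)V^2>0 .
$$
Both cases contradict (\ref{max}). The proposition is proved.

\subsection{Two lemmas on cones}

\begin{lemma}\label{onto}
Let $G\subset\C$ be a domain, and let $\|J-J_\st\|$ be small enough in
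$G\times\{|w|<1\}$. Let $X\subset G\times\{|w|\le1/2\}$ be a non-empty
maximum set. Suppose that over every boundary point of $\pi(X)$ in $G$
there is $x_0\in X$ with $X\subset C(x_0)$. Then $\pi(X)=G$.
\end{lemma}
\proof
Otherwise there is a disc $D(a,r)\subset G\setminus\pi(X)$ whose
boundary contains a point $z_0\in\pi(X)$. We may take $r$ small.
Let $x_0=(z_0,w_0)$ be as in the statement. The function
$$
r^2|z-a|^{-2}+|w-w_0|^2/(1000r^2)
$$
is strictly psh near the part of $X$ over $\overline D(z_0,10r)$.
It equals 1 at $x_0$ and is less than $1/2$ on $X$ over the boundary
circle. This contradiction proves the lemma.
\medskip

The next lemma says that the slope of a flat set cannot change
gradually through many scales.

\begin{lemma}\label{slope}
Let $(X_j,J_j)$ be $\eta_j$-flat maximum sets, $\eta_j\to0$.
Let $x_j=(z_j,w_j)\in X_j$, $|z_j|\le2$, and let $s_j\to0$ be positive
numbers with $X_j\subset\overline B(x_j,s_j)\cup C(x_j)$.
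Suppose $(X_j-x_j)/s_j$ converges to an analytic curve $Y$.
Then for every $\tau>0$ there is $\Lambda$ such that for all large $j$
$$
|w-w_j|\le\tau|z-z_j|\quad\mbox{on }X_j\setminus B(x_j,\Lambda s_j).
$$
\end{lemma}
\proof
Since $|w|\le1+2|z|$ on $Y$, the curve $Y$ is algebraic.
Hence the set $P\subset\C^{n-1}$ of limit values of $w/z$ at infinity
of $Y$ is finite. Let $F\ge0$ be a sum of squared moduli of
polynomials with zero set $P\cup\{0\}$.

We use the coordinates $\xi=(\alpha,\beta)=E_j(x_j)(x-x_j)$, whose
linear part tends to $I$. In them $J_j(0)=J_\st$. Fix $\eps>0$ and put
$u=F(\beta/\alpha)+\eps|\xi|$. On the set $|\beta|<4|\alpha|$,
$|\xi|<2/3$, the standard Levi form of $u$ is at least
$\eps|v|^2/|\xi|$. By (\ref{levi}), it differs from the Levi form for
$J_j$ by $O(\eta_j)|v|^2/|\xi|$. Thus $u$ is strictly psh there for
large $j$.

Put $K_j=X_j\cap\{\Lambda s_j\le|\xi|\le1/2\}$. If $\Lambda$ and then
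$j$ are large, the slope $\beta/\alpha$ is close to $P$ on the inner
boundary of $K_j$. It is close to $0$ on $X_j\cap\{|\xi|\ge1/2\}$.
By the maximum principle, $F(\beta/\alpha)\le2\eps$ on $K_j$.
For small $\eps$, the slope on $K_j$ therefore stays in small disjoint
balls about the points of $P\cup\{0\}$.

Suppose $0\ne p\in P$. The part of $K_j$ with slope near $p$ is open
and closed in $K_j$ and misses the outer boundary. By the maximum
principle for $|\xi|^2$, it lies on the inner boundary. This is
impossible for large $j$, because $Y$ has arbitrarily distant points
with slope near $p$. Hence $P=\{0\}$, and the lemma follows.

\subsection{Stability of complex curves}

Let $J_j\to J_\st$. We say that $X_j$ {\it converges regularly} to a
holomorphic chain $T$ at a point if, in a fixed neighborhood of the
point, $X_j$ is a $J_j$-curve for all large $j$ and $[X_j]\to T$.
The area measures then converge as well.

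\begin{theorem}\label{stability}
Let $J_j\to J_\st$ in an open set $\Omega\subset\C^n$. Let $X_j$ be
$J_j$-maximum sets converging to an analytic curve $Y$ with irreducible
components $Y_i$. Suppose every $Y_i$ contains a smooth point of $Y$ at
which $X_j$ converges regularly to $m_i[Y_i]$. Then $X_j$ converges
regularly to $T=\sum m_i[Y_i]$ at every point of $\Omega$.
\end{theorem}

Denote by $(S_k)$ the assertion that, for all such data, the conclusion
holds at the points where the Lelong number of $T$ is at most $k$.
The assertion $(S_0)$ is trivial. We argue by induction and first treat
a multiple disc.

\begin{lemma}\label{flat}
Assume $(S_{k-1})$, $k\ge1$. Let $(X_j,J_j)$ be $\eta_j$-flat maximum
sets, $\eta_j\to0$. If $X_j$ converges regularly to $k[w=0]$ at the
origin, then it does so at every point over $D_1$.
\end{lemma}
\proof
We take $j$ large and usually omit it. If $X$ is a $J$-curve over a
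disc $D$, then $\pi_*[X]$ is an integer multiple of $[D]$.
We call this integer the degree. Let $U$ be the union of all discs over
which $X$ is a $J$-curve of degree $k$. For $x\in X$ put
$$
s(x)=\sup\{|x'-x|:(x,x')\mbox{ is steep}\},\qquad\sup\emptyset=0 .
$$
By (\ref{steep}), $s(x)\le6\eta$ and
$X\subset\overline B(x,s(x))\cup C(x)$. Hence for $r\ge s(x)$, the part
of $X$ over $D(z,r)$ lies in $B(x,3r)$.

We call $x\in X$ {\it good} if $|z|\le2$, $s(x)>0$,
$D(z,s(x))\subset U$, and the area of $X$ over this disc is at most
$36\pi C_0(k+1)s(x)^2$. Consider the following condition on a point
$x=(z,w)$ and a small $R>0$:
\begin{equation}\label{box}
D(z,2R)\subset U,\qquad\area(X\cap B(x,2R))\le4\pi(k+1)R^2 .
\end{equation}
By (B), it implies that every $y\in X\cap B(x,R)$ over
$\overline D_2$ with $0<3s(y)\le R$ is good.
By hypothesis, (\ref{box}) holds for $x=0$ and $R=2\sigma$ with a small
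fixed $\sigma$. Thus all points over $D_\sigma$ with $s>0$ are good.

{\it Step 1. There is $\Lambda\ge10$ such that for large $j$ every good
point $x$ satisfies (\ref{box}) with $R=6\Lambda s(x)$, and}
\begin{equation}\label{narrow}
|w'-w|\le|z'-z|/4\quad\mbox{for }x'\in X\setminus B(x,\Lambda s(x)).
\end{equation}

Take any good points $x_j\in X_j$ along a subsequence, and put
$s_j=s(x_j)$. Passing to a further subsequence, we may assume that
$X_j'=(X_j-x_j)/s_j$ converges to a $J_\st$-maximum set
$Y\subset\overline B(0,1)\cup C(0)$. By (C), we may also assume that
over $D_1$ it converges regularly to a chain of degree $k$.
By (D), $Y$ is an analytic curve, hence an algebraic one.
Lemma \ref{slope} shows that $w/z\to0$ at infinity of $Y$.
On the other hand, by the definition of $s_j$, the curve $Y$ contains
$0$ and a point of the unit sphere with $|z|\le2|w|$.
Thus $Y$ is not a union of lines through one point: each of these lines
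would be horizontal, so there would be only one.

Give each component $Y_i$ the least of the multiplicities $m_i$ that it
has over $D_1$, and put $T=\sum m_i[Y_i]$. This is an algebraic cycle of
degree at most $k$, so its mass in any ball of radius $R$ is at most
$k\pi R^2$. If its Lelong number at a point were $k$, then $Y$ would be
a cone with vertex at that point (see \cite{Ch}).
Hence all Lelong numbers are less than $k$. By $(S_{k-1})$, the sets
$X_j'$ converge regularly to $T$ everywhere in $\C^n$.

If no $\Lambda$ satisfied (\ref{narrow}), we could choose the points
$x_j$ violating it with $\Lambda_j\to\infty$. This contradicts
Lemma \ref{slope}. Now fix $\Lambda$. A sequence of good points violating
(\ref{box}) contradicts the regular convergence just proved.
Step 1 is complete.

{\it Step 2. Every $x\in X$ over $D_1$ with $s(x)>0$ is good.}

Let $x$ be good, and let $y\in X$ lie over $\overline D_2$ with
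$|y-x|\le s(x)$ and $s(y)>0$. By (\ref{narrow}) and (\ref{steep}), a pair
$(y,x')$ with $|x'-y|>2\Lambda s(x)$ is not steep.
Thus $3s(y)\le6\Lambda s(x)$, and $y$ is good by Step 1.

If $(x,x')\in{\cal S}$, then for all nearby pairs $(y,y')\in{\cal S}$
both $s(x)$ and $s(y)$ exceed $|y-x|$. Hence $x$ is good if and only if
$y$ is. The pairs whose first point is not good therefore form an open
and closed subset of ${\cal S}$, on which $|z|\ge\sigma$.
Step 2 follows from Proposition \ref{pairs}.

{\it Step 3. The area of $X$ over $D_1$ is bounded independently of $j$.}

The points with $s=0$ lie on the graph of a 2-Lipschitz function.
The other points are good. Among their discs $D(z,s(x))$ choose a disjoint
family whose five-fold enlargements cover all of them. By Step 1, the area
of $X$ over $D(z,5s(x))$ is at most $Cs(x)^2$. Summation gives the bound.

{\it Step 4. $X$ is a $J$-curve over $D_1$.}

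We now restrict everything to $D_1$ and put $Z=D_1\setminus U$.
We may assume $Z\ne\emptyset$. By Step 2, $X\subset C(x)$ for every
$x\in X$ over $Z$. Since $U\subset\pi(X)$, Lemma \ref{onto} gives
$\pi(X)=D_1$. Thus $X$ over $Z$ is the graph of a 2-Lipschitz function $g$.
Extend $g$ to $D_1$ with the same constant, and let $\Gamma$ be its graph,
oriented by $\pi$. Then
\begin{equation}\label{near}
|w-g(z)|\le4\dist(z,Z)\quad\mbox{on }X .
\end{equation}
Let $\Theta$ be the current equal to $[X]$ over $U$ and to $k[\Gamma]$
over $Z$. It is rectifiable of finite mass by Step 3.

We show that $\Theta$ is closed. Let $W$ be the image of $[0,1]\times[X]$
over $U$ under the map $(t,z,w)\mapsto(z,g(z)+t(w-g(z)))$.
Since the degree is $k$, we have $\partial W=\Theta-k[\Gamma]$ over $U$.
Let $\chi_\eps(z)$ be a $1/\eps$-Lipschitz function with values in $[0,1]$,
equal to 0 for $\dist(z,Z)\le\eps$ and to 1 for $\dist(z,Z)\ge2\eps$.
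For a test 1-form $\vartheta$,
$$
\Theta(d\vartheta)=\lim_{\eps\to0}(\Theta-k[\Gamma])(\chi_\eps d\vartheta)
=\lim_{\eps\to0}W(d\chi_\eps\wedge d\vartheta).
$$
By (\ref{near}), the last expression is bounded by a constant times the area
of $X$ over $\{\eps\le\dist(z,Z)\le2\eps\}$. This area tends to zero.

Almost every $z\in Z$ is a density point of $Z$ at which $g$ is
differentiable. By (\ref{near}), the magnifications of $X$ at $x=(z,g(z))$
converge to the tangent plane of $\Gamma$. This plane is then a maximum set
for the constant structure $J(x)$. A totally real plane $P$ is not a maximum
set, as the function $K\dist(y,P)^2-|y|^2$ with large $K$ shows.
So the plane is $J(x)$-complex. It is positively oriented because $\eta$ is
small. By (A), the support of $\Theta$ is a $J$-curve. Since
$\pi_*\Theta=k[D_1]$, this support projects onto $D_1$, so it equals $X$.

Finally, by Steps 3 and 4 and (C), every limit of $[X_j]$ over $D_1$ is a
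multiple of $[w=0]$. The multiple is $k$ by hypothesis. The lemma is proved.
\medskip

{\bf Proof of Theorem \ref{stability} :}
Assume $(S_{k-1})$, and let $m_i=k$. The smooth points of $Y$ lying on $Y_i$
form a connected set. The points of regular convergence to $k[Y_i]$ form a
non-empty open subset of it. This subset is also closed: straighten $Y$ by
holomorphic coordinates near a limit point, and apply Lemma \ref{flat} with
the origin at a nearby point of the subset. Thus regular convergence holds at
all smooth points of $Y$ of multiplicity at most $k$.
It remains to treat the other points.

Fix $\kappa>0$ with $k+\frac12<(k+1)(1-\kappa^2)(1-\kappa)^2$.
For a ball $B$ of radius $r$, let $\kappa B$ be the closed concentric ball of
radius $\kappa r$. Given a maximum set $X$ in $B$, we call $B$
{\it $\eta$-admissible} if two conditions hold. First, $\|J-J_\st\|\le\eta$
after $B$ is rescaled to the unit ball. Second, in $B\setminus\kappa B$ the set
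$X$ is a $J$-curve of area at most $(k+\frac12)\pi r^2$.

We claim that there are $\eta,C>0$ with the following property.
Every $\eta$-admissible ball $B$ contains finitely many $\eta$-admissible balls
$B_l$ of radii $r_l$, with $\sum r_l\le r/2$, such that in
$B\setminus\bigcup\kappa B_l$ the set $X$ is a $J$-curve of area at most $Cr^2$.

Otherwise take counterexamples $X_j'$ in the unit ball $B$ with $\eta=1/j$ and
$C=j$. By (C), we may assume that they converge to a set $Y'$, regularly in
$B\setminus\kappa B$. By (E), $Y'$ is an analytic curve. Each of its components
meets $B\setminus\kappa B$. Give it the least multiplicity that it has there,
and call the resulting chain $T'$. By the monotonicity of the Lelong ratio, the
mass of $T'$ in $\kappa B$ is at most $\kappa^2$ times its total mass.
Hence the total mass is at most $(k+\frac12)\pi/(1-\kappa^2)$, and the Lelong
numbers on $\kappa B$ are at most $k$. By the first paragraph, the convergence
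to $T'$ is regular at all points of $\kappa B$ except finitely many.
Sufficiently small fixed balls about the exceptional points are
$1/j$-admissible for large $j$, and outside them the areas are bounded.
This contradiction proves the claim.

We iterate the claim. The balls of the $N$-th generation have total radius at
most $2^{-N}r$. Hence the singular set $S$ of $X$ in an $\eta$-admissible ball
has zero length, and
$$
\area X\le Cr^2\sum_{N\ge0}4^{-N}\le2Cr^2 .
$$
The boundary of $[X\setminus S]$ is a flat 1-chain supported in $S$, so it
vanishes. By (A), the closure of $X\setminus S$ is a $J$-curve. In the
complement of this curve, $X$ is a totally disconnected maximum set, hence
empty. Thus $X$ is a $J$-curve in the whole ball.

Now let the Lelong number of $T$ at $y$ be at most $k$. A small fixed ball
about $y$ is $\eta$-admissible for all large $j$. In this ball $X_j$ are
$J_j$-curves of bounded area. Every limit of $[X_j]$ agrees with $T$ off $y$,
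so it equals $T$. This proves $(S_k)$ and the theorem.

\subsection{Choice of a contact point and scaling}

We will touch the singular set by a strictly pseudoconvex hypersurface.
The next lemma ensures that the curve on the outer side is mostly transverse to
the nearby level sets. Gradients $\nabla$ and the area element $dA$ are taken
along the curve, in the Euclidean metric of a chart.

\begin{lemma}\label{contact}
Let $S$ be the singular set of a closed set $X$. Suppose $S$ is not a maximum
set. Then there are $p\in S$, a neighborhood $\Omega$ of $p$, and a smooth
strictly psh function $\rho$ in $\Omega$ such that $\rho(p)=0$, $d\rho(p)\ne0$,
$\rho\le0$ on $S\cap\Omega$, and
\begin{equation}\label{tangential}
\int_{X\cap\Omega\cap\{\rho>0,\ |\nabla\rho|^2\le\Lambda^2\rho\}}
\frac{dA}{\rho}<\infty\qquad\mbox{for every }\Lambda .
\end{equation}
\end{lemma}
\proof
By Lemma \ref{test}(b), there is a strictly psh function $u$ with $du\ne0$ on a
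closed coordinate ball $B$, whose maximum on $S\cap B$ is attained only at the
center. Let $\Omega$ be the open concentric ball of half the radius.
For $a$ in a small closed ball ${\cal A}\subset\R^{2n}$ put
$$
\rho_a=u+\langle a,\cdot\rangle-\max_{S\cap B}(u+\langle a,\cdot\rangle),
\qquad\rho^*=\max_{a\in{\cal A}}\rho_a .
$$
Then $d\rho_a\ne0$ and $L\rho_a(v)\ge c|v|^2$. Also $\rho^*\le0$ on $S\cap B$,
and $\rho^*<0$ on $S\cap B\setminus\Omega$.

We first show that $X^*=X\cap\Omega\cap\{\rho^*>0\}$ has finite area.
Let $\psi$ be a regularized maximum of $0$ and finitely many functions
$\rho_{a_i}-\eps$, with a regularization parameter much smaller than $\eps$.
Let $\chi\ge0$ be a cut-off function in $B$ equal to 1 on $\Omega$.
Since $\psi$ vanishes near $S$,
\begin{equation}\label{stokes}
\int_X\chi\,dd^c\psi=-\int_Xd\chi\wedge d^c\psi .
\end{equation}
The integrand on the right is uniformly bounded. It is supported in
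$X\cap{\rm supp}\,d\chi\cap\{\rho^*\ge0\}$, a fixed compact subset of
$X\setminus S$. Hence the area of $X\cap\Omega\cap\{\max\rho_{a_i}>2\eps\}$ is
bounded independently of $a_i$ and $\eps$, as desired.

Fix a smooth point $x\in X^*$. Put $f(a)=\rho_a(x)$ and $b(a)=\nabla\rho_a(x)$.
The function $f$ is concave. Up to a translation, $b$ is the orthogonal
projection onto the 2-plane $T_xX$. We claim that
\begin{equation}\label{average}
\int_{\{a\in{\cal A}:\ f>0,\ |b|^2\le\Lambda^2f\}}\frac{da}{f}\le C_\Lambda,
\end{equation}
with $C_\Lambda$ independent of $x$. Let $K_i$ be the part of the domain of
integration where $4^{-i-1}<f\le4^{-i}$. It lies in the convex set
$$
L_i=\{a\in{\cal A}:f>0,\ |b|\le\Lambda2^{-i}\},
$$
whose volume is $O(4^{-i})$. So each $K_i$ contributes $O(1)$.
Let $i_0$ be the first index with $K_{i_0}\ne\emptyset$. Let $i>i_0$ be such
that $K_{i'}\ne\emptyset$ for some $i'>i$. Take $a'\in K_{i_0}$, $a''\in K_{i'}$
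and $t=2^{i_0-i-1}$. Then
$$
a^*=ta'+(1-t)a''\in L_i,\qquad f(a^*)\ge2^{-i-i_0-3}.
$$
Put $\delta=2^{i_0-i+3}$. If $\delta<1$, the homothety with center $a^*$ and
ratio $1-\delta$ maps $L_i$ into $L_i\cap\{f>4^{-i}\}$.
Hence ${\rm vol}\,K_i\le2n\delta\,{\rm vol}\,L_i$, and $K_i$ contributes
$O(2^{i_0-i})$. This covers all non-empty $K_i$ except at most two, and
(\ref{average}) follows.

Integrate (\ref{average}) over $X^*$. By Fubini's theorem, $\rho=\rho_a$
satisfies (\ref{tangential}) for almost every $a$. We take for $p$ a zero of
$\rho_a$ on $S\cap B$. The lemma is proved.
\medskip

Let $\rho$ be any smooth strictly psh function with $\rho(p)=0$ and
$d\rho(p)\ne0$. After an affine change of coordinates,
\begin{equation}\label{normal}
p=0,\qquad J(0)=J_\st,\qquad\rho=\Re z+O(|x|^2).
\end{equation}
Put $\delta_s(z,w)=(z/s^2,w/s)$. As $s\to0$, we have smooth convergence
$$
(\delta_s)_*J\to J_0=J_\st+R(w),\qquad
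s^{-2}\rho\circ\delta_s^{-1}\to\rho_0=\Re z+Q(w).
$$
Here $R(w)$ is real linear in $w$, vanishes on the $z$-direction and takes
values in it. The function $Q$ is a real quadratic form.
Although $J_0$ need not be integrable, the map $w$ is $J_0$-holomorphic, and the
translations in $z$ preserve $J_0$. Passing to the limit in the Levi form gives
$L\rho_0(v)\ge c|dw(v)|^2$.

\begin{lemma}\label{model}
Let $Y\subset\{\rho_0\le0\}$ be a $J_0$-maximum set in $\{w\ne0\}$.
Then $Y$ is empty.
\end{lemma}
\proof
The function $u=\log|w|+\rho_0+e^{\rho_0}-c|w|^2/8$ is strictly psh for $w\ne0$
and bounded above on $Y$. Suppose $Y\ne\emptyset$. Along a maximizing sequence,
$\Re z$ and $\log|w|$ stay bounded. Translate the points of the sequence,
together with $Y$, to $\Im z=0$ and pass to a limit. We obtain a maximum set on
which $u$ attains its maximum. This contradiction proves the lemma.
\medskip

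Suppose $s_j\to0$ and $\delta_{s_j}X$ converges to a subset $Y$ of the line
$\{w=0\}$. The map $(z,w)\mapsto(z,\lambda w)$ fixes $Y$ and takes $J_0$ to
$J_\st+\lambda^{-2}R$. Hence, if $\lambda_j\to\infty$ slowly enough, the maps
$\Phi_j(z,w)=(z/s_j^2,\lambda_jw/s_j)$ satisfy
\begin{equation}\label{phi}
(\Phi_j)_*J\to J_\st,\qquad\Phi_jX\to Y .
\end{equation}

\subsection{Proof of Theorem \ref{main}}

Suppose the singular set $S$ of a maximum set $X$ is not a maximum set.
Take $p$ and $\rho$ from Lemma \ref{contact} and coordinates (\ref{normal}).
Near $p$, the set $X\cap\{\rho>0\}$ is a $J$-curve in $\{\rho>0\}$.
On this curve put
$$
\theta=\frac{\Im z}{\rho},\qquad\tau=\frac{|w|^2}{\rho},\qquad
q=\frac{|\nabla\rho|}{\rho},\qquad b=\rho^{-1/2}.
$$
Fix $K>1$. We work near $p$ in the region $|\theta|\le K$, $\tau\le K$.
There $|x|=O(\sqrt\rho)$. Since $J-J_\st$ and $d\rho-\Re dz$ are $O(|x|)$, we have
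$|\nabla z|/\rho=O(q+b)$ and
$$
d\log\rho\wedge d\theta=\bigl(q^2+O(bq+b^2)\bigr)\,dA .
$$
Also $d\theta=O(q+b)$ and $d\tau=-\tau\,d\log\rho+O(b)$. Therefore
$$
d\tau\wedge d\theta=-\bigl(\tau q^2+O(bq+b^2)\bigr)\,dA .
$$
Let $\chi(\theta)=\max(K-|\theta|,0)$. Let $\psi(\tau)$ equal 1 for $\tau\le1/K$,
vanish for $\tau\ge K$, and be linear in between. Fix a small $t>0$.
For $s^2<t/e^2$ let $g(\rho)$ equal 1 on $[es^2,t]$, vanish outside $[s^2,et]$,
and be linear in $\log\rho$ on the two remaining intervals.
Stokes' formula for the compactly supported Lipschitz form $g\psi\chi\,d\theta$
gives
$$
\int_{s^2<\rho<es^2}\psi\chi\,\bigl(q^2+O(bq+b^2)\bigr)dA
+\int g|\psi'|\chi\,\bigl(\tau q^2+O(bq+b^2)\bigr)dA={\rm const}.
$$
The constant is an integral over $\{t<\rho<et\}$ and does not depend on $s$.

Take $\Lambda$ large. Where $q>\Lambda b$, both expressions in brackets are at
least $c(q^2+b^2)$; here we use that $\tau\ge1/K$ on the support of $\psi'$.
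Where $q\le\Lambda b$, the function $q^2+b^2$ is integrable by (\ref{tangential}).
Hence
\begin{equation}\label{bounds}
\sup_s\int_{s^2<\rho<es^2}\psi\chi\,(q^2+b^2)\,dA<\infty,\qquad
\int_{0<\rho<t}|\psi'|\chi\,(q^2+b^2)\,dA<\infty .
\end{equation}
Splitting in the same way and letting $\Lambda\to\infty$, we also get
\begin{equation}\label{vertical}
\int_{s^2<\rho<es^2}\psi\chi\,b^2\,dA\to0\qquad\mbox{as }s\to0 .
\end{equation}

Where $\rho$ is comparable to $s^2$, the area element of $\delta_sX$ is
$O(q^2+b^2)\,dA$. Since $K$ is arbitrary, the second bound in (\ref{bounds}) shows
that the area of $\delta_sX$ tends to zero on compact subsets of
$\{\rho_0>0,\ w\ne0\}$. Let $Y=\lim\delta_{s_j}X$ for some $s_j\to0$.
By (B), $Y$ misses this open set. By Lemma \ref{model}, $Y\subset\{w=0\}$.

Choose $\Phi_j$ as in (\ref{phi}). Then $Y$ is a $J_\st$-maximum set containing $0$,
so it is the whole line. Near the point $(1,0)$, the sets $\Phi_jX$ are curves with
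area element $O(q^2+\lambda_j^2b^2)\,dA$. By (\ref{bounds}) and (\ref{vertical}),
their areas are bounded if $\lambda_j$ grows slowly enough. By (C), a subsequence
converges regularly at $(1,0)$. By Theorem \ref{stability}, it converges regularly
at the origin. Thus $X$ is a $J$-curve near $p$, which contradicts $p\in S$.
Theorem \ref{main} is proved.

\section{Maximum sets bounded by a real curve}

\begin{theorem}\label{edge}
Let $\gamma$ be a smooth real 1-dimensional submanifold, closed in an open set
$\Omega\subset M$. Let $X$ be a maximum set in $\Omega\setminus\gamma$.
Suppose that its closure $\overline X$ in $\Omega$ is not a maximum set.
Then some point $p\in\gamma$ has a neighborhood $\Omega'$ with the properties:
\begin{itemize}
\item[(i)] $\overline X$ is not a maximum set in $\Omega'$;
\item[(ii)] $X$ is a $J$-curve in $\Omega'\setminus\gamma$;
\item[(iii)] in suitable coordinates, $X\cap\Omega'$ is a Lipschitz graph over a
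half-disc, and $\gamma\cap\Omega'$ is its edge over the diameter.
\end{itemize}
\end{theorem}
\proof
Take a function $\rho$ from Lemma \ref{test}(b) for $\overline X$.
Consider those $a\in\R^{2n}$ for which $d(\rho+\langle a,\cdot\rangle)$ vanishes on
$T_x\gamma+JT_x\gamma$ at some $x\in\gamma$. They form the image of a manifold of
dimension $2n-1$. We add to $\rho$ a small linear function not of this kind.
The new function has a local maximum on $\overline X$ at a point $p$, which must lie
on $\gamma$. This gives (i) for every neighborhood of $p$.

Subtract a constant and use coordinates (\ref{normal}). The tangent vector to $\gamma$
at $p$ has a non-zero $z$-component. Hence $\delta_s\gamma$ converges smoothly to a real
line $l\subset\{w=0\}$. Since $\rho\le0$ on $X$ near $p$, Lemma \ref{model} shows that a
limit $Y$ of $\delta_{s_j}\overline X$ lies in $\{w=0,\ \Re z\le0\}$.
We apply the maps $\Phi_j$ from (\ref{phi}), with $\lambda_j$ so slow that
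$\Phi_j\gamma\to l$ smoothly. We then straighten $\Phi_j\gamma$ in $B(0,10)$ by
diffeomorphisms that fix $0$ and tend smoothly to the identity.
We obtain $J_j\to J_\st$ and closed sets $X_j\to Y$ that are maximum sets off $l$.

The set $Y\setminus l$ is open and closed in $\{w=0\}\setminus l$. So $Y$ misses one of
the two half-planes. After a rotation, $l=\{\Re z=0,\ w=0\}$ and still
$Y\subset\{\Re z\le0\}$.

For real $y$ with $|y|\le4$ write $z-iy=a+ib$, and put
$$
u=\sqrt{|w|^2+\eps^2}+|w|^2+\tfrac1{10}\,(a+a^2/4-b^2/8).
$$
The first term is convex with gradient at most 1. By (\ref{levi}), $u$ is strictly
$J_j$-psh for large $j$, uniformly in $\eps>0$ and $y$. We have $u\le\eps$ on $l$.
On the half-circle $a^2+b^2=1$, $a\le0$, the last bracket is at most $-1/8$.
So for large $j$ we also have $u\le\eps$ on $X_j\cap\{|w|<1\}$ over $bD(iy,1)$.
By the maximum principle, this inequality holds over $D(iy,1)$.
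We let $\eps\to0$ and take $b=0$. Using $X_j\to Y$ for the points with $|\Re z|\ge1$,
we obtain
\begin{equation}\label{wedge}
|w|\le-\tfrac1{10}\Re z\qquad\mbox{on }X_j\cap\{|z|\le4,\ |w|<1\}.
\end{equation}

By (\ref{wedge}) and (\ref{steep}), no steep pair contains a point of $l$.
Also $X_j$ has no points over $D(1/2,1/2)$. We apply Proposition \ref{pairs} with the
center moved to $z=1/2$, with $\sigma=1/2$ and ${\cal P}={\cal S}$. It shows that there
are no steep pairs over $D_{1/2}$. Hence $X_j$ is there a 2-Lipschitz graph over some
set. Since $p\in\overline X$, this set meets the half-disc $D_{1/2}\cap\{\Re z<0\}$.
By Lemma \ref{onto}, it contains the half-disc. Together with (\ref{wedge}) this gives
(iii). As in Step 4 of Lemma \ref{flat}, almost all tangent planes of the graph are
positively oriented complex lines. Now (ii) follows from (A). The theorem is proved.

\section{Gluing $J$-curves to real curves}

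In this section $(M,J)$ admits a smooth strictly psh exhaustion function.
The {\it hull} of a compact set $K\subset M$ is the compact set
$$
\widehat K=\{x\in M:u(x)\le\max_Ku\mbox{ for all smooth psh functions }u
\mbox{ on }M\}.
$$
For $(\C^n,J_\st)$ it is the polynomial hull.

\begin{theorem}\label{hull}
{\rm(a)} Let $K=\widehat K$ be a compact set, possibly empty. Let $\gamma$ be a smooth
real 1-dimensional submanifold, closed in $M\setminus K$, with $K\cup\gamma$ compact.
Then $X=\widehat{K\cup\gamma}\setminus(K\cup\gamma)$ is a $J$-curve in
$M\setminus(K\cup\gamma)$.

{\rm(b)} Let $K=\emptyset$, so that $\gamma$ consists of finitely many Jordan curves
$\gamma_i$. Then $X$ has finite area, and $\partial[X]=\sum m_i[\gamma_i]$ with integer
$m_i$.

{\rm(c)} If $K=\emptyset$, $\gamma$ is connected and $\widehat\gamma\ne\gamma$, then
$\partial[X]=\pm[\gamma]$ and the smooth part of $X$ is connected.
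\end{theorem}

We need the local maximum principle for hulls, see \cite{Ro1}, and we include its short
proof.

\begin{lemma}\label{rossi}
Let $K\subset M$ be compact. For every compact set $F$ disjoint from $\widehat K$ there
is a smooth psh function $v\ge0$ that vanishes near $\widehat K$ and is positive and
strictly psh on $F$. Moreover, $\widehat K\setminus K$ is a maximum set in $M\setminus K$.
\end{lemma}
\proof
For $x\in F$ take a psh function $u$ with $u(x)>\max_Ku$. Adding a small multiple of the
exhaustion function, we make it strictly psh. Compose it with a convex non-decreasing
function that vanishes exactly up to a level between these two values. A finite sum of
such compositions gives $v$.

Let $B$ be a closed coordinate ball disjoint from $K$. Suppose a strictly psh function
$\rho$ has a strict maximum $0$ on $\widehat K\cap B$ at the center $p$.
For small $\eps>0$, the set $F=bB\cap\{\rho\ge-2\eps\}$ misses $\widehat K$.
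Then $Cv>\rho+\eps$ on $bB$ for large $C$. A regularized maximum of $Cv$ and $\rho+\eps$
in $B$, extended by $Cv$, is psh on $M$. It vanishes on $K$ and is positive at $p$.
This contradiction proves the lemma.
\medskip

{\bf Proof of Theorem \ref{hull} :}
(a) By Lemma \ref{rossi}, $X$ is a maximum set in $M\setminus(K\cup\gamma)$.
By Theorem \ref{main}, so is its singular set $S$. Suppose $S\ne\emptyset$.
Some strictly psh function on $M$ is larger at a point of $S$ than anywhere on $K$.
It attains its maximum on the compact set $\overline S$ outside $K$.
So $\overline S$ is not a maximum set in $M\setminus K$. By Theorem \ref{edge}, there is
an open set $\Omega'\subset M\setminus K$ in which $\overline S$ is not a maximum set and
such that $\gamma\cap\Omega'\subset\overline S$.

We claim that $\overline X$ is a maximum set in $\Omega'$. Otherwise we apply
Theorem \ref{edge} to $X$ in $\Omega'$. By (ii), some point of $\gamma\cap\Omega'$ has a
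neighborhood disjoint from $S$, which is impossible.

The singular set of $\overline X$ in $\Omega'$ is closed, contains $S\cap\Omega'$, and
lies in $S\cup\gamma$. Hence it equals $\overline S\cap\Omega'$. By Theorem \ref{main}, it
is a maximum set. This contradicts the choice of $\Omega'$, so $S=\emptyset$.

(b) The squared distance $\rho$ to $\gamma$ in a Riemannian metric is smooth and strictly
psh near $\gamma$. Apply (\ref{stokes}) with a regularized maximum $\psi$ of $\rho-\eps$ and
$0$, and with a cut-off function $\chi$ equal to 1 near $\gamma$. Letting $\eps\to0$, we see
that the area of $X$ is finite. Thus $\partial[X]$ is an integral flat cycle supported in
$\gamma$. It has the stated form by the constancy theorem (\cite{Fe}, 4.1.31).

(c) The non-empty compact set $\overline X$ is not a maximum set. By Theorem \ref{edge}, near
some $p\in\gamma$ the curve $X$ is a graph over a half-disc. Hence the multiplicity of
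$\gamma$ is $\pm1$. By the argument in (b), every connected component of the smooth part of
$X$ has boundary $m[\gamma]$ for some $m$. Here $m\ne0$ by Stokes' formula, since $M$ carries
a strictly psh function. So every component meets the graph near $p$, whose smooth part is
connected. Theorem \ref{hull} is proved.

\begin{corollary}\label{boundary}
Let $\gamma\subset M$ be a smooth oriented Jordan curve. The following conditions are
equivalent:
\begin{itemize}
\item[(i)] there is a $J$-curve $X$ in $M\setminus\gamma$, relatively compact in $M$ and of
finite area, with $\partial[X]=[\gamma]$;
\item[(ii)] $\int_\gamma\lambda\ge0$ for every smooth 1-form $\lambda$ on $M$ such that
$d\lambda(e,Je)\ge0$ for all tangent vectors $e$.
\end{itemize}
The curve $X$ is then unique and equals $\widehat\gamma\setminus\gamma$.
\end{corollary}
\proof
Stokes' formula shows that (i) implies (ii). Assume (ii), and suppose $\widehat\gamma=\gamma$.
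Take a compactly supported 1-form $\lambda_0$, closed near $\gamma$, with
$\int_\gamma\lambda_0=-1$. Take $v$ from Lemma \ref{rossi} for $K=\gamma$ and
$F={\rm supp}\,d\lambda_0$. For large $C$, the form $\lambda_0+Cd^cv$ violates (ii).
Hence $\widehat\gamma\ne\gamma$, and Theorem \ref{hull}(c) gives a curve with boundary
$\pm[\gamma]$. The sign is positive by (ii), applied to $d^c$ of the exhaustion function.

If $X$ satisfies (i), then $\int_Xdd^cv=0$ for every $v$ from Lemma \ref{rossi}.
Hence $X\subset\widehat\gamma\setminus\gamma$. Equality holds because the smooth part of the
latter curve is connected. This proves the corollary.
\medskip

{\bf Remarks.}

1. Let $f_j$ be $J$-holomorphic maps of compact bordered Riemann surfaces whose boundaries lie
in shrinking neighborhoods of $\gamma$. By the maximum principle and Theorem \ref{hull}, the
images accumulate only on $\gamma$ and on a fixed $J$-curve of finite area. No bound on their
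area, genus or boundary length is needed.

2. We use the smoothness of $\gamma$ in Section 4. We do not know whether Alexander's theorem
\cite{Al} on rectifiable curves extends to almost complex manifolds. We also do not study the
pointwise regularity of $X$ along all of $\gamma$.

\end{document}
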